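\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\Lp}{\Lambda_{\mathrm{per}}}
\newcommand{\hd}{\hat d}
\newcommand{\hl}{\hat\ell}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[The rate function on relatively hyperbolic groups]{Analyticity and phase transition of the rate function for random walks on relatively hyperbolic groups}
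\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Large deviations, random walks, hyperbolic groups, relatively hyperbolic groups, free products, strict convexity}
\subjclass[2020]{60B15, 60F10, 60G50, 20F67}

\begin{abstract}
We determine the shape of the large deviation rate function for the word length of a symmetric, finitely supported random walk on a group which is hyperbolic relative to amenable subgroups. It is affine up to a critical speed, and real-analytic with positive second derivative beyond it. The critical speed vanishes if and only if the derivative of the Green function diverges at the radius of convergence. In particular, the rate function is analytic and strictly convex on every non-elementary hyperbolic group, whereas for the simple random walk on $\Z^d\ast\Z^d$ it is strictly convex exactly when $d\leq4$. This answers questions of Corso. Above the escape rate, analyticity and strict convexity hold on all non-elementary relatively hyperbolic groups, without symmetry.
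\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main result}

Cram\'er's theorem for bounded independent random variables has two parts. Deviations of the empirical mean have a well-defined exponential cost, and this cost is an analytic, strictly convex function of the deviation. For the distance travelled by a random walk on a group with features of negative curvature, the first part is now known in considerable generality. The proofs rest on subadditivity and give little information on the resulting function. This article is about the second part.

Let $G$ be a group with a finite symmetric generating set $S$ and associated word length $\ell$. We call a probability measure $\mu$ on $G$ \emph{admissible} if its support is finite and generates $G$ as a semigroup. Let $Y_n=X_1\cdots X_n$ be the random walk with independent increments of law $\mu$. Its \emph{escape rate}, \emph{maximal speed} and \emph{spectral radius} are
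\[
\lambda=\lim_n\frac{\E[\ell(Y_n)]}n,\qquad L=\lim_n\frac{\|\ell(Y_n)\|_\infty}n,\qquad \rho=\limsup_n\P(Y_n=e)^{1/n}.
\]
We also set
\[
Z_n(t)=\E[e^{t\ell(Y_n)}],\qquad \La(t)=\lim_n\frac1n\log Z_n(t)\qquad(t\in\R).
\]

Corso~\cite{Corso} proved the large deviation principle for $\frac1n\ell(Y_n)$ on free products. Boulanger, Mathieu, Sert and Sisto~\cite{BMSS} proved it on hyperbolic spaces, and Corso then treated relatively hyperbolic groups. We need the following special case.

\begin{thm}[\cite{Corso2}]\label{existence}
Let $G$ be a non-elementary relatively hyperbolic group, $\ell$ a word length and $\mu$ an admissible measure. Then $\bigl(\frac1n\ell(Y_n)\bigr)_{n\geq1}$ satisfies the large deviation principle with rate function $I(x)=\sup_{t\in\R}\{tx-\La(t)\}$.
\end{thm}

The article~\cite{Corso} ends with two questions, posed in its Section~6.2 both for free products and for hyperbolic groups. The first is whether $I$ is always strictly convex. The second asks how regular $I$ is, and how its derivative behaves at the ends of its effective domain. It is known that $I$ vanishes only at $\lambda$ (\cite{BMSS,Choi}), and on hyperbolic spaces Aoun, Mathieu and Sert~\cite{AMS} obtained a second-order expansion at that point. For aperiodic finite-range walks on free groups, strict convexity follows from work of Lalley~\cite{Lalley}, which uses the algebraicity of the Green function. To our knowledge, both questions have remained open for general hyperbolic groups. We state the answer in this case first.

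\begin{thm}\label{hyperbolic}
Let $G$ be a non-elementary hyperbolic group, $\ell$ any word length and $\mu$ a symmetric admissible measure. Then $I$ is real-analytic with $I''>0$ on the whole interior $(0,L)$ of its effective domain. Its one-sided derivative is finite at $0$ and infinite at $L$.
\end{thm}

For free products the answer can be different. Our main result gives a necessary and sufficient condition for strict convexity, in a class of groups which includes hyperbolic groups, free products of amenable groups and lattices in simple Lie groups of rank one.

\begin{thm}\label{main}
Let $G$ be non-elementary and hyperbolic relative to amenable subgroups, $\ell$ any word length and $\mu$ a symmetric admissible measure. There are $x_c\in[0,\lambda)$ and $t_c\in(-\infty,0)$ with the following properties.
\begin{enumerate}
\item On $[0,x_c]$ we have $I(x)=-\log\rho+t_cx$. On $(x_c,L)$ the function $I$ is real-analytic and $I''>0$.
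\item The critical speed $x_c$ is zero if and only if
\begin{equation}\label{divergent}
\sum_{n\geq1}n\rho^{-n}\,\P(Y_n=e)=\infty.
\end{equation}
\item The function $I$ is finite exactly on $[0,L]$ and is of class $C^1$ on $[0,L)$. Moreover, $I'(0)=t_c$ and $I'(x)\to\infty$ as $x\to L$.
\item For every compact set $J\subset(x_c,L)$ there are $K,C>0$ such that, for all $x\in J$ and $n\geq C$,
\begin{equation}\label{sharp}
C^{-1}\,\frac{e^{-nI(x)}}{\sqrt n}\leq\P\bigl(|\ell(Y_n)-nx|\leq K\bigr)\leq C\,\frac{e^{-nI(x)}}{\sqrt n}.
\end{equation}
\end{enumerate}
\end{thm}

Thus $I$ has at most one singularity in $(0,L)$. Strict convexity on $[0,L]$ and analyticity on $(0,L)$ are both equivalent to~\eqref{divergent}, so they do not depend on the generating set. Both alternatives occur among the walks studied in~\cite{Corso}.

\begin{cor}\label{lattices}
For the simple random walk on $\Z^d\ast\Z^d$ and any word length, $I$ is strictly convex on $[0,L]$ if and only if $d\leq4$. For $d\geq5$ it is affine near $0$, and fails to be analytic at exactly one point of $(0,L)$.
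\end{cor}

The analytic part of Theorem~\ref{main} comes from a statement which needs neither symmetry nor amenability. If $H_1,\dots,H_q$ are the peripheral subgroups, define
\[
\Lp(t)=\limsup_n\frac1n\log\E\bigl[e^{t\ell(Y_n)};\,Y_n\in\{e\}\cup H_1\cup\dots\cup H_q\bigr]
\]
and $\cU=\{t\in\R:\La(t)>\Lp(t)\}$.

\begin{thm}\label{general}
Let $G$ be any non-elementary relatively hyperbolic group, $\ell$ any word length and $\mu$ any admissible measure. The set $\cU$ is open and contains $[0,\infty)$, and $\La$ is real-analytic with $\La''>0$ on $\cU$. The rate function is real-analytic with $I''>0$ on $\La'(\cU)$, which contains an interval $(x_*,L)$ with $x_*<\lambda<L$. The estimate~\eqref{sharp} holds on compact subsets of $\La'(\cU)$.

If $G$ is hyperbolic, assertions \emph{(1)}, \emph{(3)} and \emph{(4)} of Theorem~\ref{main} hold without the symmetry assumption.
\end{thm}

\begin{rmk}
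Walks satisfying~\eqref{divergent} are called \emph{divergent} in the study of local limit theorems (\cite{Dussaule}). The closest precedents for assertion (2) come from branching random walks, through the growth rate of the Green function over spheres, which is essentially the inverse function of $\La$. Sidoravicius, Wang and Xiang~\cite{SWX} proved that this growth rate has critical exponent $1/2$ on hyperbolic groups. For walks on free products whose steps lie in the factors, Candellero, Gilch and M\"uller~\cite{CGM} found exponent $1$ or $1/2$, according to the finiteness of the derivative of the Green function. Conditions akin to $\La>\Lp$ appear in the work of Dussaule, Wang and Yang~\cite{DWY}.
\end{rmk}

\subsection{Outline of the strategy}
We weight each trajectory by $e^{t\ell(Y_n)}$. For $t\in\cU$, the trajectories which progress slowly in the relative Cayley graph, or which backtrack in it, carry an exponentially small part of the weight. We use this to cut trajectories canonically into pieces whose lengths have exponential tails. The scheme is that of Kesten's irreducible bridges~\cite{Kesten} and of Ornstein--Zernike theory~\cite{CIV}. For unweighted walks on surface groups, a renewal structure was built in~\cite{HMM}.

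The word length is not additive over the pieces. However, word geodesics cross a ball of fixed radius at every cut, so a finite automaton computes the length up to an error which is bounded independently of the number of pieces. Recording distances on a ball is the idea behind Cannon's cone types, and a related device is used by Gou\"ezel~\cite{Gouezel2}. In this way $\La$ is determined by the Perron eigenvalue of a finite matrix with analytic entries.

For the criterion~\eqref{divergent} we prove that
\[
\La'(t)^{-1}\asymp\sum_{n\geq0}(n+1)e^{-n\La(t)}\,\P(Y_n=e)\qquad\text{as }t\downarrow t_c.
\]
Marking a point on the geodesic from $e$ to $Y_n$ splits it into two branches. Marking a point on the trajectory produces a tripod, whose third branch is travelled twice and accounts for the series above. Tripod estimates of this kind appear in~\cite{Gouezel,Dussaule}.

\subsection{Outline of the article}
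Section~\ref{prelim} collects the geometric and probabilistic preliminaries. Section~\ref{mgf} studies $\La$ and $\Lp$. Theorem~\ref{general} is proved in Section~\ref{analytic}, and the other results in Section~\ref{strict}. Section~\ref{final} lists some problems left open.

\section{Random walks on relatively hyperbolic groups}\label{prelim}

The letters $c,C$ denote positive constants which may change from line to line. We write $f\asymp g$ if $cg\leq f\leq Cg$.

\subsection{Word length and relative length}
Let $G$ be hyperbolic relative to $H_1,\dots,H_q$, the case $q=0$ being that of hyperbolic groups. We assume that $G$ is \emph{non-elementary}: it is not virtually cyclic and each $H_i$ is a proper subgroup. Then $G$ is non-amenable. The subgroups $H_i$ are finitely generated and undistorted (\cite{Osin}).

Let $d(x,y)=\ell(x^{-1}y)$. Fix a finite symmetric set $S'\supset S$, large enough for the conventions of~\cite[Chap.~3]{Osin}, and put $\cX=\{e\}\cup S'\cup H_1\cup\dots\cup H_q$. The generating set $\cX$ defines the \emph{relative} length $\hl\leq\ell$ and the relative metric $\hd\leq d$. We write $[x,y]$ for the vertex set of an arbitrary $\hd$-geodesic from $x$ to $y$. Its \emph{middle vertex} is the one at relative distance $\lfloor\hd(x,y)/2\rfloor$ from $x$. Geodesics for $d$ are called \emph{word geodesics}. Gromov products always refer to $\hd$:
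\[
(x|y)_z=\tfrac12\bigl(\hd(x,z)+\hd(y,z)-\hd(x,y)\bigr)\leq\hd(z,[x,y]).
\]
There is an integer $\delta\geq1$ for which the following standard facts hold.
\begin{itemize}
\item[(H1)] $(x|z)_o\geq\min\{(x|y)_o,(y|z)_o\}-\delta$ for all $o,x,y,z\in G$.
\item[(H2)] Every $v\in[x,y]$ satisfies $d(v,[x,z]\cup[z,y])\leq\delta$.
\item[(H3)] Every $v\in[x,y]$ is within $d$-distance $\delta$ of every word geodesic from $x$ to $y$. In particular, $d(x,v)+d(v,y)\leq d(x,y)+2\delta$.
\item[(H4)] For $y\in G$, the points of $H_i$ which are $\hd$-nearest to $y$ form a set of $d$-diameter at most $\delta$.
\item[(H5)] There are $f_1,\dots,f_4\in G$ with $\hl(f_i^k)\geq|k|$ and $(f_i^k|f_j^l)_e\leq\delta$ for all $i\neq j$ and $k,l\in\Z$.
\end{itemize}
Here (H1) is hyperbolicity of the relative Cayley graph, (H2) is~\cite[Thm.~3.26]{Osin}, and (H3) is~\cite[Lem.~8.8]{Hruska}. Property (H4) is an instance of bounded coset penetration (\cite[Thm.~3.23]{Osin}). For (H5), take powers of four independent loxodromic elements (see~\cite{Osin2}). By (H1) and (H5), for any $x\in G$ and $k\in\Z$,
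\begin{equation}\label{schottky}
(f_i^k|x)_e>2\delta\quad\text{for at most one index }i.
\end{equation}

\subsection{Geometric lemmas}

\begin{lem}\label{log}
For every $D$ there is $C$ with the following property. If $n\geq2$ and $d(x_{i-1},x_i)\leq D$ for $1\leq i\leq n$, then every $v\in[x_0,x_n]$ is within $d$-distance $C\log n$ of some $x_i$.
\end{lem}
\begin{proof}
Bisect the sequence repeatedly, applying (H2) each time. Then $v$ is within $d$-distance $\delta\lceil\log_2n\rceil$ of some $[x_{i-1},x_i]$. By (H3), the latter lies within $d$-distance $D+\delta$ of $x_i$.
\end{proof}

\begin{lem}\label{overlap}
If $v\in[z,x]$ and $\hd(z,v)<(x|y)_z-\delta$, then $d(v,[z,y])\leq\delta$. Moreover, for all $g,h\in G$,
\begin{equation}\label{subadd}
(\ell-\hl)(gh)\leq(\ell-\hl)(g)+(\ell-\hl)(h)+C.
\end{equation}
\end{lem}
\begin{proof}
We have $\hd(v,[x,y])\geq(x|y)_z-\hd(z,v)>\delta$, so the first claim follows from (H2). The second is equivalent to
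\[
d(x,y)\leq d(x,z)+d(z,y)-2(x|y)_z+C,
\]
which is trivial if $(x|y)_z\leq\delta+1$. Otherwise choose $v$ as in the first claim, with $\hd(z,v)\geq(x|y)_z-\delta-1$. By (H3), $d(x,v)\leq d(x,z)-d(z,v)+C$ and $d(v,y)\leq d(z,y)-d(z,v)+C$. Add these inequalities and use $d\geq\hd$.
\end{proof}

\begin{lem}\label{bottleneck}
Let $\theta\geq3\delta$, and suppose that $\hd(x',y')\geq20\theta$, $(x|y')_{x'}\leq4\theta$ and $(x'|y)_{y'}\leq4\theta$. Then the middle vertex $v$ of $[x',y']$ is within $d$-distance $2\delta$ of $[x,y]$, and within $d$-distance $3\delta$ of every word geodesic from $x$ to $y$.
\end{lem}
\begin{proof}
Since $(x|v)_{x'}\leq(x|y')_{x'}$, we have
\[
\hd(v,[x,x'])\geq(x|x')_v=\hd(x',v)-(x|v)_{x'}\geq6\theta-1>2\delta.
\]
Likewise $\hd(v,[y',y])>2\delta$. Two applications of (H2) place $v$ within $d$-distance $2\delta$ of $[x',x]\cup[x,y]\cup[y,y']$, hence of $[x,y]$. Now use (H3).
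\end{proof}

The next lemma is a three-point version of~\cite[Lem.~2.4]{Gouezel} and~\cite[Lem.~5.3]{Dussaule}.

\begin{lem}\label{tripod}
There is a finite set $F\subset G$ such that, for all $x_1,x_2,x_3\in G$, one can choose $a_1,a_2,a_3\in F$ with $d(e,[a_ix_i,a_jx_j])\leq C$ whenever $i\neq j$.
\end{lem}
\begin{proof}
Let $F=\{f_i^{100\delta}:1\leq i\leq4\}$. By~\eqref{schottky} we can choose distinct $a_i\in F$ with $(e|a_ix_i)_{a_i}=(a_i^{-1}|x_i)_e\leq2\delta$. As $(e|a_j)_{a_i}\geq99\delta$, (H1) gives $(a_ix_i|a_j)_{a_i}\leq3\delta$. Also $\hd(a_i,a_j)\geq198\delta$. Apply Lemma~\ref{bottleneck} with $\theta=3\delta$ to the points $a_ix_i,a_i,a_j,a_jx_j$. The middle vertex of $[a_i,a_j]$ is at bounded $d$-distance from $e$, by (H3).
\end{proof}

Given $g,h\in G$, apply the lemma with $x_1=g^{-1}$, $x_2=h$ and $x_3=e$, and put $g\star h=ga_1^{-1}a_2h$. Then $d(g,[e,g\star h])\leq C$. It follows that
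\begin{equation}\label{star}
|\ell(g\star h)-\ell(g)-\ell(h)|\leq C,\qquad\#\{(g,h):g\star h=z\}\leq C(1+\hl(z)).
\end{equation}

\subsection{Words and Green functions}
Let $\mu$ be admissible, $A=\supp\mu$ and $D=\max_A\ell$. A \emph{word} is a finite sequence $w=(w_1,\dots,w_n)$ of letters of $A$. We write
\[
|w|=n,\qquad\bar w=w_1\cdots w_n\in G,\qquad\mu(w)=\prod_i\mu(w_i),\qquad W_t(w)=\mu(w)e^{t\ell(\bar w)}.
\]
The \emph{weight} $W_t$ of a set of words is the sum of the weights of its elements, so that $Z_n(t)=W_t(A^n)$.

For each $g\in G$ fix a word $\xi_g$ with value $g$ and $|\xi_g|\leq C\ell(g)$. Then $\mu(\xi_g)\geq e^{-C\ell(g)}$. Supermultiplicativity gives $\P(Y_n=e)\leq\rho^n$, and appending $\xi_{g^{-1}}$ yields
\begin{equation}\label{pointwise}
\P(Y_n=g)\leq e^{C\ell(g)}\rho^n.
\end{equation}

Put $R=1/\rho$ and $\cG_r(x,y)=\sum_nr^n\,\P(Y_n=x^{-1}y)$. Since $G$ is non-amenable, $R>1$ and $\cG_R(e,e)<\infty$ (\cite[Thm.~7.8, Cor.~12.5]{Woess}). Decomposing at the first visit to $y$ gives
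\begin{equation}\label{super}
\cG_r(x,y)\,\cG_r(y,z)\leq\cG_r(e,e)\,\cG_r(x,z).
\end{equation}
Hence, uniformly for $a$ in a finite set and $r$ in a compact subset of $(0,R]$,
\begin{equation}\label{glue}
\cG_r(e,g)\,\cG_r(e,h)\leq C\,\cG_r(e,gah).
\end{equation}

\section{The limiting logarithmic moment generating function}\label{mgf}

In this section and the next, the peripheral subgroups are arbitrary and $\mu$ need not be symmetric. The sequence $Z_n(t)$ is submultiplicative for $t\geq0$ and supermultiplicative for $t\leq0$. So $\La$ is well defined, convex and non-decreasing, and $Z_n(t)\leq e^{n\La(t)}$ for $t\leq0$. Both $\La$ and $\Lp$ are $D$-Lipschitz, so $\cU$ is open. Clearly $\log\rho\leq\Lp\leq\La$.

\begin{lem}\label{elementary}
There is $t_c\in(-\infty,0)$ such that $\La(t)=\log\rho$ if and only if $t\leq t_c$. For $t\geq0$ we have $tL-C\leq\La(t)\leq tL$. If $\La$ is of class $C^2$ near a point $t>t_c$, then $\La''(t)>0$.
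\end{lem}
\begin{proof}
By~\eqref{pointwise}, $Z_n(t)\leq C\rho^n$ when $t$ is sufficiently negative, while $\La(0)=0>\log\rho$. This gives $t_c$. The second claim holds because each word of length $n$ has probability at least $(\min_A\mu)^n$.

For the third, choose $j\geq1$ with $\P(Y_j=e)>0$, and write $\mu^{*j}=p\delta_e+(1-p)\mu_1$ with $0<p<1$ and $\mu_1$ a probability measure. Let $\La_1$ be the analogue of $\La$ for $\mu_1$. The binomial formula gives $e^{j\La}=p+(1-p)e^{\La_1}$. Thus $\log(e^{j\La}-p)$ is convex, and differentiating twice we get
\[
\La''\geq\frac{jp\,(\La')^2}{e^{j\La}-p}.
\]
Finally, $\La'(t)>0$ by convexity, as $t>t_c$.
\end{proof}

We now show that slow progress in the relative metric is no cheaper than ending in a peripheral subgroup.

\begin{lem}\label{slow}
For all $t\in\R$ and $\eps>0$ there is $\beta>0$ such that, for large $n$,
\[
W_t\{w\in A^n:\hl(\bar w)\leq\beta n\}\leq e^{n(\Lp(t)+\eps)}.
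\]
\end{lem}
\begin{proof}
Put $a_k(n)=e^{-n(\Lp(t)+\eps/2)}\,W_t\{w\in A^n:\hl(\bar w)\leq k\}$. By the definition of $\Lp$ and~\eqref{pointwise}, the sequence $a_1(n)$ is bounded.

Let $|w|=n\geq2$ and $\hl(\bar w)\leq2k$, and let $v$ be the middle vertex of $[e,\bar w]$. By Lemma~\ref{log} we can write $w=uu'$, where $h=\bar u^{-1}v$ satisfies $\ell(h)\leq C\log n$. The words $u\xi_h$ and $\xi_{h^{-1}}u'$ have values $v$ and $v^{-1}\bar w$, both of relative length at most $k$. Together with $|u|$ they determine $w$. By (H3), the product of their weights is at least $n^{-C}W_t(w)$. Hence, for some $C_1$,
\[
a_{2k}(n)\leq n^{C_1}\max\{a_k(n_1)a_k(n_2):n_1+n_2\leq n+C_1\log n\}.
\]

Choose $n_0\geq2$ such that $2C_1\log n\leq\sqrt n/5$ for $n\geq n_0$. We claim that, for some $K\geq1$,
\[
\log a_k(n)\leq K\bigl(\sqrt k-\tfrac12\bigr)\sqrt n\qquad(n\geq0,\ k=1,2,4,\dots).
\]
For $K$ large this holds when $k=1$. It also holds when $n\leq n_0k$, because $\log a_k(n)\leq Cn$. If it holds for $k$ and $n>2kn_0$, then
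\begin{align*}
\log a_{2k}(n)&\leq C_1\log n+K\bigl(\sqrt{2k}-\tfrac1{\sqrt2}\bigr)\sqrt{n+C_1\log n}\\
&\leq K\bigl(\sqrt{2k}-\tfrac1{\sqrt2}\bigr)\sqrt n+2KC_1\log n\leq K\bigl(\sqrt{2k}-\tfrac12\bigr)\sqrt n.
\end{align*}
This proves the claim. Apply it with $\beta n\leq k<2\beta n$, where $K\sqrt{2\beta}\leq\eps/2$.
\end{proof}

The following proof is in the spirit of the divergence criterion of Dal'bo, Otal and Peign\'e~\cite{DOP}.

\begin{prop}\label{positive}
The set $\cU$ contains $[0,\infty)$.
\end{prop}
\begin{proof}
A non-elementary walk with bounded steps on a separable hyperbolic space makes linear progress, outside an event of exponentially small probability (\cite[Thm.~1.2]{MT}). Applied to $\hd$, this gives $\Lp(0)<0=\La(0)$.

Fix $t>0$. Given two words, insert between them a word of bounded length so that the value of the result is the $\star$-product of their values. By~\eqref{star},
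\[
Z_m(t)Z_n(t)\leq C\sum_{0\leq j\leq C}Z_{m+n+j}(t)\leq CZ_{m+n}(t).
\]
Fekete's lemma then gives $Z_n(t)\leq Ce^{n\La(t)}$.

Let $\tilde Z_n=\E[e^{t(\ell-\hl)(Y_n)}]$. By~\eqref{subadd} and Fekete's lemma, $\tilde\La=\lim_n\frac1n\log\tilde Z_n$ exists and $\tilde Z_n\geq ce^{n\tilde\La}$. Since $\hl\leq1$ on the peripheral subgroups, $\Lp(t)\leq\tilde\La\leq\La(t)$. Let $\frac12e^{-\La(t)}\leq r<e^{-\La(t)}$. From~\eqref{star}, \eqref{glue} and the inequality $\hl(g\star h)\leq\hl(g)+\hl(h)+C$ we obtain
\begin{align*}
\Bigl(\sum_nr^n\tilde Z_n\Bigr)^2&\leq C\sum_{z\in G}(1+\hl(z))\,e^{-t\hl(z)}\,\cG_r(e,z)\,e^{t\ell(z)}\\
&\leq C\sum_nr^nZ_n(t)\leq\frac C{1-re^{\La(t)}}.
\end{align*}
If $\tilde\La=\La(t)$, the left-hand side is at least $c(1-re^{\La(t)})^{-2}$, which is absurd as $r\uparrow e^{-\La(t)}$. Hence $\Lp(t)<\La(t)$.
\end{proof}

\section{Analyticity of the rate function}\label{analytic}

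Fix $t_0\in\cU$, and write $W=W_{t_0}$ and $\La_0=\La(t_0)$. Constants may now depend on $t_0$. After replacing the $f_i$ by powers, we may assume that they are the values of words of a common length $m_0$.

\subsection{Two families of negligible words}
Given $\beta>0$, call a word $w$ \emph{slow} if $\hl(\bar w)\leq20\beta|w|$. Call it \emph{defective} if it is slow, or if it has a prefix $u$ with $(e|\bar w)_{\bar u}\geq\beta|w|/2$.

\begin{lem}\label{defective}
There are $\beta\in(0,1/(20m_0)]$, $\kappa>0$ and $n_0$ such that, for $n\geq n_0$, the defective words of length $n$ have total weight at most $e^{n(\La_0-\kappa)}$.
\end{lem}
\begin{proof}
Since $\Lp(t_0)<\La_0$, Lemma~\ref{slow} deals with slow words once $\beta$ is small enough. Fix such a $\beta$.

Suppose that $|w|=n$ is large and $(e|\bar w)_{\bar u}\geq\beta n/2$. Let $v\in[\bar u,e]$ satisfy $\hd(\bar u,v)=\lfloor\beta n/4\rfloor$. By Lemmas~\ref{overlap} and~\ref{log}, the trajectory of $w$ is within $d$-distance $C\log n$ of $v$ at two times $i\leq|u|\leq j$. Then $j-i\geq cn$, and the letters between these times multiply to an element $h$ with $\ell(h)\leq C\log n$. There are at most $n^C$ triples $(i,j,h)$.

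Fix one of them, and replace the letters between times $i$ and $j$ by $\xi_h$. This does not change $\bar w$. By~\eqref{pointwise}, the words corresponding to this triple therefore weigh at most
\[
n^C\rho^{j-i}Z_{n-(j-i)+|\xi_h|}(t_0)\leq\exp\bigl(n\La_0-cn(\La_0-\log\rho)+o(n)\bigr).
\]
As $\La_0>\log\rho$, the lemma follows.
\end{proof}

We fix these $\beta,\kappa,n_0$. Given an integer $M$, a \emph{block} is a word of length $M$. When $t_0<0$, subadditivity of $\ell$ bounds weights in the wrong direction. The next lemma remedies this.

\begin{lem}\label{additive}
Suppose $t_0<0$, and let $\eps>0$. There is $\kappa'>0$ such that the following holds for every sufficiently large $M$. The concatenations of blocks $w=b_0\cdots b_N$, of length $n=(N+1)M$, which satisfy $\sum_j\ell(\bar b_j)>\ell(\bar w)+\eps n$ have total weight at most $e^{n(\La_0-\kappa')}$ when $N$ is large.
\end{lem}
\begin{proof}
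Let $M_1\geq n_0$ be large and put $c_1=\beta/D$. Consider a word $u$ of length $m>M_1$ which is not slow. By Lemma~\ref{log}, its trajectory passes within $C\log m$ of the middle vertex of $[e,\bar u]$. Splitting it there and using (H3), we get $u=u'u''$ with
\[
|u'|,|u''|\geq c_1m,\qquad\ell(\bar u')+\ell(\bar u'')\leq\ell(\bar u)+\sqrt m.
\]
Apply this recursively to $w$. We end with a partition of $w$ into pieces $u_k$ of length at least $c_1M_1$, where every piece longer than $M_1$ is slow. Distribute each error $\sqrt m$ equally among the $m$ letters concerned. The lengths of the successive words containing a given letter decrease by a factor at most $1-c_1$, so
\begin{equation}\label{pieces}
\sum_k\ell(\bar u_k)\leq\ell(\bar w)+CM_1^{-1/2}n.
\end{equation}

Let $\eps_1=\eps/(3D)$. The number of possible partitions is at most $e^{n\omega(M_1)}$, where $\omega(M_1)\to0$ as $M_1\to\infty$. Use~\eqref{pieces}, Lemma~\ref{defective} for the pieces longer than $M_1$, and $Z_m(t_0)\leq e^{m\La_0}$ for the others. The words whose long pieces have total length at least $\eps_1n$ then weigh at most
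\[
\exp\Bigl(n\bigl(\La_0-\kappa\eps_1+\omega(M_1)+C|t_0|M_1^{-1/2}\bigr)\Bigr)\leq e^{n(\La_0-\kappa\eps_1/2)},
\]
provided $M_1$ is large enough.

For any other word, the pieces which are not contained in a single block have total length at most $\eps_1n+NM_1$. Subadditivity and~\eqref{pieces} give
\[
\sum_j\ell(\bar b_j)\leq\ell(\bar w)+\bigl(CM_1^{-1/2}+D\eps_1+DM_1/M\bigr)n.
\]
This is at most $\ell(\bar w)+\eps n$ if we take first $M_1$ and then $M$ large.
\end{proof}

\subsection{Cuts}
Let $M\geq n_0$ be a multiple of $m_0$ such that $\theta=\beta M\geq3\delta$. A block $b$ is \emph{fast} if $\hl(\bar b)\geq20\theta$. For a sequence of blocks $w=(b_0,\dots,b_N)$, put $y_0=e$, $y_{j+1}=y_j\bar b_j$ and $d_j=\hl(\bar b_j)$. For $0\leq i<j\leq N$ consider the conditions
\begin{align*}
\mathrm F(i,j):&\qquad(y_j|y_{j+1})_{y_i}\geq d_i+(j-i-2)\theta,\\
\mathrm B(i,j):&\qquad(y_i|y_{i+1})_{y_{j+1}}\geq d_j+(j-i-2)\theta.
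\end{align*}
They depend only on $b_i,\dots,b_j$, and they are exchanged when the order of the points is reversed.

\begin{defn}
An index $i\in\{0,\dots,N\}$ is a \emph{cut} of $w$ if $b_i$ is fast, $\mathrm F(i,j)$ holds for all $j>i$, and $\mathrm B(a,i)$ holds for all $a<i$. The sequence $w$ is \emph{irreducible} if none of $1,\dots,N-1$ is a cut. It is a \emph{bridge} from $b_0$ to $b_N$ if $0$ and $N$ are cuts.
\end{defn}

Let $i$ be a cut. Iterating (H1) gives $(z_1|z_p)_o\geq\min_{1\leq m<p}\{(z_m|z_{m+1})_o-m\delta\}$ for any points $z_1,\dots,z_p$. Take $o=y_i$ and $z_m=y_{i+m}$. Since $\theta\geq\delta$, we find $(y_{i+1}|y_j)_{y_i}\geq d_i-2\theta$ for $i<j\leq N+1$. Together with the mirror argument, this shows that for $0\leq a\leq i<j\leq N+1$,
\begin{equation}\label{aligned}
(y_i|y_j)_{y_{i+1}}\leq2\theta,\qquad(y_a|y_{i+1})_{y_i}\leq2\theta,\qquad(y_a|y_j)_{y_i}\leq3\theta.
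\end{equation}
The third inequality follows from the second by (H1), because $(y_{i+1}|y_j)_{y_i}\geq18\theta$.

\begin{lem}\label{factor}
An index $k$ is a cut of $w$ if and only if it is a cut of both $(b_0,\dots,b_k)$ and $(b_k,\dots,b_N)$. In that case, the cuts of $w$ are exactly the cuts of these two sequences.
\end{lem}
\begin{proof}
The first claim is the definition. For the second, by symmetry it suffices to prove that $\mathrm F(i,k)$ implies $\mathrm F(i,j)$ when $i<k<j$ and $k$ is a cut. The third inequality of~\eqref{aligned} at the cut $k$ gives
\[
(y_j|y_{j+1})_{y_i}\geq\hd(y_i,y_k)+(y_j|y_{j+1})_{y_k}-6\theta.
\]
Now $\hd(y_i,y_k)\geq(y_k|y_{k+1})_{y_i}$. By $\mathrm F(i,k)$ and $\mathrm F(k,j)$, the right-hand side is thus at least $d_i+d_k+(j-i-10)\theta$. Since $d_k\geq20\theta$, condition $\mathrm F(i,j)$ holds.
\end{proof}

A bridge ending at $b$ and a bridge starting at $b$ can therefore be glued, by identifying the two copies of $b$, to form a bridge. Conversely, every bridge with $N\geq1$ is obtained in exactly one way by gluing irreducible bridges with at least two blocks each.

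For every block $b$ fix a relative geodesic $[e,\bar b]$, with middle vertex $v(b)$, and put $v_j=y_jv(b_j)$. Let $B=\{x\in G:\ell(x)\leq3\delta\}$.

\begin{lem}\label{crossing}
If $i_1<\dots<i_m$ are cuts of $w$, then every word geodesic from $e$ to $\bar w$ meets the balls $v_{i_1}B,\dots,v_{i_m}B$ in this order.
\end{lem}
\begin{proof}
The geodesic meets $v_{i_1}B$, by~\eqref{aligned} and Lemma~\ref{bottleneck}. It remains to show that, if $i<k$ are cuts and $x\in v_iB$, every word geodesic from $x$ to $\bar w$ meets $v_kB$. As $v_i\in[y_i,y_{i+1}]$, condition $\mathrm B(i,k)$ gives
\[
(y_i|v_i)_{y_{k+1}}\geq(y_i|y_{i+1})_{y_{k+1}}\geq d_k-\theta.
\]
By~\eqref{aligned}, $(y_i|y_k)_{y_{k+1}}\geq d_k-2\theta$. So (H1) yields $(v_i|y_k)_{y_{k+1}}\geq d_k-3\theta$, that is, $(v_i|y_{k+1})_{y_k}\leq3\theta$. Hence $(x|y_{k+1})_{y_k}\leq4\theta$, and Lemma~\ref{bottleneck} applies to $x,y_k,y_{k+1},\bar w$.
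\end{proof}

\begin{prop}\label{gap}
For $M$ large enough there is $\kappa''>0$ such that the irreducible sequences with $n=(N+1)M$ letters have total weight at most $Ce^{n(\La_0-\kappa'')}$.
\end{prop}
\begin{proof}
We claim that any index $i$ which is not a cut belongs to an interval of $m\geq1$ indices, within which at least $m/3$ consecutive blocks form a defective word. If $b_i$ is not fast, take $m=1$. Otherwise we may assume by symmetry that some $\mathrm F(i,j)$ fails. Take the interval $\{i,\dots,j\}$, so that $m=j-i+1$. With $P_1=(y_i|y_j)_{y_{i+1}}$ and $P_2=(y_i|y_{j+1})_{y_j}$, the failure reads
\[
\hd(y_{i+1},y_j)-2P_1-P_2<(m-3)\theta.
\]
If $m=2$, this says $P_2>\theta$, so $b_ib_{i+1}$ is defective. If $m\geq3$, either $b_{i+1}\cdots b_{j-1}$ is slow, or $2P_1+P_2>19(m-2)\theta\geq6m\theta$. In the latter case one of $b_i\cdots b_{j-1}$ and $b_i\cdots b_j$ is defective. This proves the claim.

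A finite family of intervals has a disjoint subfamily covering at least half of its union. So an irreducible sequence with $N\geq4$ contains disjoint defective words, made of whole blocks, of total length at least $(N-1)M/6\geq n/10$. These words and the remaining single blocks form a partition of $w$ into pieces $u_k$. There are at most $4^{N+1}$ ways to choose such a partition and to specify its defective pieces.

Let $\eps=\kappa/(20(2+|t_0|))$. If $t_0\geq0$, then $W(w)\leq\prod_kW(u_k)$ by subadditivity. If $t_0<0$, discard the words in Lemma~\ref{additive}. The others satisfy
\[
\sum_k\ell(\bar u_k)\leq\sum_j\ell(\bar b_j)\leq\ell(\bar w)+\eps n,
\]
so that $W(w)\leq e^{|t_0|\eps n}\prod_kW(u_k)$. Take $M$ so large that $4\leq e^{\eps M}$ and $Z_M(t_0)\leq e^{M(\La_0+\eps)}$. By Lemma~\ref{defective}, the irreducible sequences which have not been discarded weigh at most
\[
\exp\bigl(n(\La_0+(2+|t_0|)\eps-\kappa/10)\bigr)=e^{n(\La_0-\kappa/20)}.\qedhere
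\]
\end{proof}

We fix such an $M$. Constants may depend on it from now on.

\subsection{A finite transfer matrix}
Let $\Phi$ be the finite set of functions $\varphi\colon B\to\Z$ which are $1$-Lipschitz for $d$ and vanish at $e$. A \emph{state} is a pair $(b,\varphi)$, where $b$ is a fast block and $\varphi\in\Phi$. For an irreducible bridge $\pi=(b_0,\dots,b_N)$ with $N\geq1$, define
\[
T_\pi\varphi(x')=\min_{x\in B}\{\varphi(x)+d(v_0x,v_Nx')\}\quad(x'\in B),\qquad\sigma(\pi,\varphi)=T_\pi\varphi(e).
\]
Then $T_\pi\varphi-\sigma(\pi,\varphi)\in\Phi$. Draw an edge labelled $\pi$, with \emph{duration} $N$ and \emph{cost} $\sigma(\pi,\varphi)$, from $(b_0,\varphi)$ to $(b_N,T_\pi\varphi-\sigma(\pi,\varphi))$. By Lemma~\ref{factor}, the directed paths issuing from $(b,\varphi)$ correspond bijectively to the bridges starting at $b$.

If a bridge $w$ has cuts $0=i_0<\dots<i_m=N$, the total cost of the corresponding path is
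\[
\min\Bigl\{\varphi(x_0)+\sum_{k=1}^md(v_{i_{k-1}}x_{k-1},v_{i_k}x_k):x_0,\dots,x_m\in B,\ x_m=e\Bigr\}.
\]
This is at least $\ell(\bar w)-C$ by the triangle inequality, and at most $\ell(\bar w)+C$ by Lemma~\ref{crossing}. Thus
\begin{equation}\label{cost}
|\text{total cost}-\ell(\bar w)|\leq C,
\end{equation}
whatever the number of cuts and the initial function $\varphi$.

The blocks representing the elements $f_i^{M/m_0}$ are fast, since $20\beta\leq1/m_0$. A pair $(b,b')$ of fast blocks is a bridge as soon as $(\bar b^{-1}|\bar b')_e\leq\theta$. By~\eqref{schottky}, any two fast blocks are therefore joined by a bridge of three blocks. Choose a strongly connected component $\cC$ of the state graph which no edge leaves. By what we have just seen, every fast block is the first coordinate of some state of $\cC$. So every bridge labels at least one, and at most $|\Phi|$, paths in $\cC$.

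Let $Q(z,t)$ be the matrix indexed by $\cC$ whose $(s,s')$-entry is the sum of
\begin{equation}\label{edge}
z^N\mu(b_1\cdots b_N)\,e^{t\sigma(\pi,\varphi)}
\end{equation}
over all edges from $s$ to $s'$. Put $z(t)=e^{-M\La(t)}$.

\begin{prop}\label{analyticity}
The function $\La$ is real-analytic near $t_0$, and
\[
\sum_ne^{-n\La(t_0)}Z_n(t_0)=\infty.
\]
\end{prop}
\begin{proof}
We have $W_t(w)\leq e^{D|t-t_0||w|}W(w)$. By Proposition~\ref{gap}, the sum of $z^NW_t(w)$ over all irreducible sequences converges for $(z,t)$ near $(z(t_0),t_0)$. By~\eqref{cost}, the entries of $Q$ are holomorphic near that point. We work with real $(z,t)$ in this neighbourhood. There $Q$ is non-negative and irreducible, so its spectral radius $\chi(z,t)$ is a simple eigenvalue and is real-analytic. All durations are at least $1$, whence $\partial_z\chi\geq\chi/z>0$.

By~\eqref{cost}, the sum of $z^NW_t(w)$ over all bridges is comparable to the sum of the entries of $\sum_mQ^m$. It is thus finite if and only if $\chi(z,t)<1$.

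A sequence without cuts is irreducible. Any other sequence splits, at its first and last cuts, into an irreducible head, a bridge and an irreducible tail. By Lemma~\ref{crossing}, its weight is comparable to the product of the weights of the three parts. Consequently,
\[
\sum_{N\geq0}z^NZ_{(N+1)M}(t)<\infty\quad\Longleftrightarrow\quad\chi(z,t)<1.
\]
The series has radius of convergence $z(t)$, which is continuous in $t$. Hence $\chi(z(t),t)=1$ for $t$ near $t_0$, and the series diverges at $z(t)$. By the implicit function theorem, $z(t)$ is analytic.
\end{proof}

\begin{prop}\label{local}
The estimate~\eqref{sharp} holds, for every sufficiently large $K$, uniformly for $x=\La'(t)$ with $t$ near $t_0$.
\end{prop}
\begin{proof}
Since $I(x)=tx-\La(t)$, we must show that
\begin{equation}\label{tilted}
e^{-n\La(t)}\,W_t\{w\in A^n:|\ell(\bar w)-nx|\leq K\}\asymp n^{-1/2}.
\end{equation}
Fix $s_0\in\cC$ and give each edge the mass~\eqref{edge} with $z=z(t)$. As $\chi=1$, the matrix $Q$ is diagonally conjugate to an irreducible stochastic matrix. So the first-return loops at $s_0$ have total mass $1$, and their duration and cost $(N,\sigma)$ define a probability measure $\nu_t$ on $\Z^2$. Deleting $s_0$ from $Q$ leaves a matrix of spectral radius less than $1$. Hence $\nu_t$ has exponential moments, uniformly for $t$ near $t_0$. It depends continuously on $t$, and its support does not depend on $t$. Differentiating the total mass twice gives
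\[
\E_{\nu_t}[\sigma-MxN]=0,\qquad\E_{\nu_t}[(\sigma-MxN)^2]=M\La''(t)\,\E_{\nu_t}[N].
\]
The last quantity is positive by Lemma~\ref{elementary}. Therefore $\supp\nu_t$ generates a lattice $\mathcal L$ of rank two.

The total mass of the loops at $s_0$ with duration $N\geq1$ and cost $k$ is
\[
U(N,k)=\sum_{m\geq1}\nu_t^{*m}(N,k)=2\sum_{m\geq1}\tilde\nu^{*m}(N,k),\qquad\text{where }\tilde\nu=\sum_{j\geq1}2^{-j}\nu_t^{*j}.
\]
The support of $\tilde\nu$ is a semigroup, so its differences generate $\mathcal L$. Its mean has the form $(a,Mxa)$ with $a>0$. The local central limit theorem on $\mathcal L$ (see~\cite[\S22]{BR}) applies uniformly in $t$. It gives $\tilde\nu^{*m}\leq C/m$ everywhere, and $\tilde\nu^{*m}\geq c/m$, for large $m$, at the points of $\mathcal L$ within $O(\sqrt m)$ of the mean. Splitting the sum of $m$ variables into two halves, and applying Chebyshev's inequality to one of them, improves the upper bound to
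\[
\tilde\nu^{*m}(N,k)\leq C\min\{m^{-1},(N-ma)^{-2}\}.
\]
Summing over $m$, we find that $U(N,k)\leq CN^{-1/2}$ for all $k$. We also find that $U(N,k)\geq cN^{-1/2}$ if $(N,k)\in\mathcal L$, $N$ is large and $k-MxN$ is bounded.

For the lower bound in~\eqref{tilted}, choose $(N,k)\in\mathcal L$ with $0\leq n-(N+1)M\leq C$ and $|k-nx|\leq C$. Extend the corresponding bridges to words of length $n$, and use~\eqref{cost}.

For the upper bound we may assume that $M$ divides $n$, since deleting fewer than $M$ letters changes $\ell$ by a bounded amount. Every path in $\cC$ extends to a loop at $s_0$ by adding two paths from a fixed finite list. So the sum of $z(t)^NW_t(w)$ over the bridges with given $N$ and given $\ell(\bar w)$ is at most $C(1+N)^{-1/2}$. Now decompose general sequences as in the previous proof. The contributions of heads, tails and sequences without cuts decay exponentially in their lengths, by Proposition~\ref{gap}. Summing over them gives the bound $Cn^{-1/2}$.
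\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Since $\cU\subset(t_c,\infty)$, the claims about $\cU$ and $\La$ follow from Propositions~\ref{positive} and~\ref{analyticity} and Lemma~\ref{elementary}. For $t\in\cU$ and $x=\La'(t)$, Legendre duality gives $I(x)=tx-\La(t)$, $I'(x)=t$ and $I''(x)=1/\La''(t)$. Thus $I$ is analytic with $I''>0$ on $\La'(\cU)$. Proposition~\ref{local} and compactness give~\eqref{sharp}.

By Lemma~\ref{elementary}, $\La'(t)\to L$ as $t\to\infty$, and $I$ is finite exactly on $[0,L]$. In particular $I'(x)\to\infty$ as $x\to L$. The only zero of $I$ is $\La'(0)$, which therefore equals $\lambda$. As $\cU$ contains an interval $(t_*,\infty)$ with $t_*<0$, its image contains an interval $(x_*,L)$ with $x_*<\lambda<L$.

Suppose now that
\begin{equation}\label{flat}
\Lp(t)=\log\rho\quad\text{for all }t\leq0,
\end{equation}
which holds by definition if $G$ is hyperbolic and $q=0$. Then $\cU=(t_c,\infty)$. Put $x_c=\lim_{t\downarrow t_c}\La'(t)$, so that $\La'(\cU)=(x_c,L)$ and $x_c<\lambda$. The subdifferential of $\La$ at $t_c$ is $[0,x_c]$, so $I(x)=t_cx-\log\rho$ on this interval. Finally, $I'(x)\to t_c$ as $x\downarrow x_c$. Hence~\eqref{flat} implies assertions (1), (3) and (4) of Theorem~\ref{main}.
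\end{proof}

\section{Strict convexity of the rate function}\label{strict}

From now on $\mu$ is symmetric and the subgroups $H_i$ are amenable. We use the Ancona inequalities up to the spectral radius. They are due to Gou\"ezel~\cite[Thm.~2.3]{Gouezel} for hyperbolic groups, and to Dussaule and Gekhtman~\cite{DG} in general. The latter phrase them in terms of transition points, which are at bounded distance from the vertices of relative geodesics and conversely (\cite[Prop.~8.13]{Hruska}).

\begin{thm}[\cite{Gouezel,DG}]\label{ancona}
Let $\mu$ be a symmetric admissible measure on a non-elementary relatively hyperbolic group. For every $K$ there is $C$ such that
\[
\cG_r(x,z)\leq C\,\cG_r(x,y)\,\cG_r(y,z)
\]
whenever $1\leq r\leq R$ and $d(y,[x,z])\leq K$.
\end{thm}

For $r<R$, set
\[
\cG^{(2)}_r(g)=\sum_{y\in G}\cG_r(e,y)\,\cG_r(y,g)=\sum_{n\geq0}(n+1)r^n\,\P(Y_n=g)
\]
and $\eta(r)=\cG_r^{(2)}(e)=\sum_y\cG_r(e,y)^2$. Condition~\eqref{divergent} says that $\eta(r)\to\infty$ as $r\uparrow R$.

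\subsection{The contribution of the peripheral subgroups}

\begin{lem}\label{peripheral}
Property~\eqref{flat} holds. Moreover, uniformly for $1\leq r<R$ and $t\leq t_c/2$,
\[
\sum_{h\in\cX}\ell(h)\,\cG_r(e,h)\,e^{t\ell(h)}\leq C,\qquad\sum_{h\in\cX}\cG_r^{(2)}(h)\,e^{t\ell(h)}\leq C\eta(r).
\]
\end{lem}
\begin{proof}
Let $H$ be a peripheral subgroup and $\tau\geq1$ the first return time to $H$. The measure $\gamma_r(h)=\E[r^\tau;\tau<\infty,Y_\tau=h]$ on $H$ is symmetric, and $\cG_r(e,h)=\sum_{j\geq0}\gamma_r^{*j}(h)$ for $h\in H$. In particular its support generates $H$.

Suppose that $\gamma_R(H)>1$. Some finitely supported symmetric restriction $\gamma$ of $\gamma_R$ then has mass greater than $1$. By Kesten's amenability criterion (\cite[Cor.~12.5]{Woess}), $\gamma^{*2j}(e)$ grows exponentially, which contradicts $\cG_R(e,e)<\infty$. So $\gamma_R(H)\leq1$, and $\gamma_r(H)\leq r/R$. It follows that $\sum_nr^n\,\P(Y_n\in H)<\infty$ for every $r<R$. This proves~\eqref{flat}.

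By~\eqref{super} and symmetry, $\cG_r(e,h)\leq\cG_R(e,e)$. By the Cauchy--Schwarz inequality, $\cG_r^{(2)}(h)\leq\eta(r)$. These bounds deal with the finite set $\{e\}\cup S'$. They also deal with every $H$ of polynomial growth, because $H$ is undistorted.

Suppose that $H$ does not have polynomial growth. By the theorems of Gromov and Varopoulos (\cite[Chap.~VI]{VSC}), the convolution powers of any symmetric generating probability measure on $H$ decay, in supremum norm, faster than any power. Hence $\|\gamma_R^{*j}\|_\infty=O(j^{-a})$ for every $a$. Put $s=|t_c|/4$. For $j\geq2$, separate the elements with $\ell(h)\leq3s^{-1}\log j$, whose number is polynomial in $j$, from the others. This gives $\sum_h\gamma_R^{*j}(h)e^{-s\ell(h)}\leq Cj^{-3}$. Therefore
\begin{equation}\label{summable}
\sum_{h\in H}\sum_{j\geq0}(j+1)\,\gamma_R^{*j}(h)\,e^{-s\ell(h)}<\infty.
\end{equation}
As $\ell(h)e^{t\ell(h)}\leq Ce^{-s\ell(h)}$, the first estimate follows.

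For $y\in G$, choose a $\hd$-nearest point $p=p(y)\in H$. Let $h\in H$. Either $\hd(y,h)=\hd(y,p)+1$, and then $p$ lies on a relative geodesic from $y$ to $h$; or $h$ is also a nearest point, and then $d(p,h)\leq\delta$ by (H4). In both cases Theorem~\ref{ancona} applies at $p$. Using it for $e$ and for $h$, we get
\[
\cG_r(e,y)\,\cG_r(y,h)\leq C\,\cG_r(e,p)\,\cG_r(p,y)^2\,\cG_r(p,h).
\]
Summing over $y$ yields
\[
\cG_r^{(2)}(h)\leq C\eta(r)\sum_{p\in H}\cG_R(e,p)\,\cG_R(p,h)=C\eta(r)\sum_{j\geq0}(j+1)\,\gamma_R^{*j}(h).
\]
The second estimate now follows from~\eqref{summable}.
\end{proof}

\subsection{The critical speed}

\begin{prop}\label{speed}
Uniformly for $t_c<t\leq t_c/2$, we have $\La'(t)\asymp1/\eta(e^{-\La(t)})$.
\end{prop}
\begin{proof}
For such $t$ we have $1<e^{-\La(t)}<R$. For $1\leq r<e^{-\La(t)}$, consider the convergent series
\begin{align*}
\Theta&=\sum_g\cG_r(e,g)\,e^{t\ell(g)}=\sum_nr^nZ_n(t),\\
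\Theta_1&=\sum_g(1+\ell(g))\,\cG_r(e,g)\,e^{t\ell(g)}=\sum_nr^n\bigl(Z_n(t)+Z_n'(t)\bigr),\\
\Theta_2&=\sum_{g,y}\cG_r(e,y)\,\cG_r(y,g)\,e^{t\ell(g)}=\sum_n(n+1)r^nZ_n(t).
\end{align*}
Note that $\Theta\geq1$. We claim that, uniformly in $r$ and $t$,
\begin{equation}\label{comparison}
\Theta_1\asymp\Theta^2,\qquad\Theta_2\asymp\eta(r)\,\Theta^2.
\end{equation}

\emph{Upper bounds.} The terms with $g=e$ contribute $\cG_r(e,e)$ to $\Theta_1$ and $\eta(r)$ to $\Theta_2$. For each $g\neq e$ fix a relative geodesic $[e,g]$. Each of its edges gives a factorization $g=xhx'$ with $h\in\cX$, and the triple $(x,h,x')$ determines both $g$ and the edge. By two applications of (H3),
\[
e^{t\ell(g)}\leq Ce^{t\ell(x)}e^{t\ell(h)}e^{t\ell(x')}.
\]
By Theorem~\ref{ancona}, $\cG_r(e,g)\leq C\,\cG_r(e,x)\,\cG_r(e,h)\,\cG_r(e,x')$. Also $\ell(g)$ is at most the sum of $\ell(h)$ over all edges. The first estimate of Lemma~\ref{peripheral} thus gives $\Theta_1\leq C\Theta^2$.

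Given $y$ as well, (H2) shows that each vertex of $[e,g]$ is within $d$-distance $\delta$ of $[e,y]$ or of $[y,g]$. So there is an edge for which $d(x,[e,y])\leq\delta$ and $d(xh,[y,g])\leq\delta$. For this edge,
\[
\cG_r(e,y)\,\cG_r(y,g)\leq C\,\cG_r(e,x)\,\cG_r(x,y)\,\cG_r(y,xh)\,\cG_r(e,x').
\]
The sum over $y$ of the two middle factors is $\cG_r^{(2)}(h)$. The second estimate of Lemma~\ref{peripheral} gives $\Theta_2\leq C\eta(r)\Theta^2$.

\emph{Lower bounds.} The inequality $\Theta^2\leq C\Theta_1$ follows from~\eqref{star} and~\eqref{glue}, since $\hl\leq\ell$.

Given $x_1,x_2,x_3\in G$, let $z_i=a_ix_i$ be as in Lemma~\ref{tripod}, and put $g=z_1^{-1}z_2$ and $y=z_1^{-1}z_3$. By~\eqref{glue}, symmetry and the bound $\ell(g)\leq\ell(x_1)+\ell(x_2)+C$,
\[
\cG_r(e,y)\,\cG_r(y,g)\,e^{t\ell(g)}\geq c\,\cG_r(e,x_1)e^{t\ell(x_1)}\,\cG_r(e,x_2)e^{t\ell(x_2)}\,\cG_r(e,x_3)^2.
\]
By (H3), the point $z_1^{-1}$ is at bounded $d$-distance from all word geodesics between the points $e,g,y$. It is therefore close to a fixed word geodesic from $e$ to $g$, and its distance from $e$ is $\frac12(\ell(g)+\ell(y)-d(g,y))+O(1)$. So there are boundedly many possibilities for $z_1$ given $(g,y)$, and hence for $(x_1,x_2,x_3)$. Summing over the triples gives $\Theta_2\geq c\,\eta(r)\Theta^2$, and~\eqref{comparison} is proved.

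We conclude that $\Theta_1/\Theta_2\asymp1/\eta(r)$. This ratio is the average of the numbers
\[
\frac{1+Z_n'(t)/Z_n(t)}{n+1}
\]
with respect to the weights $(n+1)r^nZ_n(t)$. These numbers tend to $\La'(t)$, since the convex functions $\frac1n\log Z_n$ converge to $\La$, which is differentiable at $t$. By Proposition~\ref{analyticity}, the sum of the weights tends to infinity as $r\uparrow e^{-\La(t)}$. Hence $\Theta_1/\Theta_2\to\La'(t)$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Lemma~\ref{peripheral} gives~\eqref{flat}, which implies assertions (1), (3) and (4), as shown at the end of Section~\ref{analytic}. As $t\downarrow t_c$, we have $e^{-\La(t)}\uparrow R$ and $\La'(t)\to x_c$. By Proposition~\ref{speed}, $x_c=0$ if and only if $\eta(r)\to\infty$ as $r\uparrow R$. This is assertion (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hyperbolic} and Corollary~\ref{lattices}]
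For a symmetric admissible measure on a non-elementary hyperbolic group, $\P(Y_{2n}=e)\asymp\rho^{2n}n^{-3/2}$ by~\cite[Thm.~1.1]{Gouezel}. So~\eqref{divergent} holds, and Theorem~\ref{main} applies with $x_c=0$.

The group $\Z^d\ast\Z^d$ is hyperbolic relative to its two factors. Its simple random walk has period two, and $\P(Y_{2n}=e)\asymp\rho^{2n}n^{-\alpha}$, with $\alpha=3/2$ for $d\leq4$ and $\alpha=d/2$ for $d\geq5$ (Cartwright~\cite{Cartwright}; see also~\cite[\S17]{Woess}). Thus~\eqref{divergent} holds exactly when $d\leq4$.
\end{proof}

\section{Concluding remarks and open questions}\label{final}

\subsection{The affine regime}
For $0<x<x_c$, Theorem~\ref{main} says that
\[
I(x)=\frac x{x_c}\,I(x_c)+\Bigl(1-\frac x{x_c}\Bigr)\log\frac1\rho.
\]
This is the cost of travelling at speed $x_c$ for a fraction $x/x_c$ of the time, and spending the rest in a single loop. When~\eqref{divergent} holds, strict convexity shows that a loop of macroscopic duration is never optimal at a positive speed.

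\subsection{Some open problems}
The existence results of~\cite{Corso,Corso2} allow infinitely supported measures, which we have not treated. The following questions remain even for finite support.
\begin{enumerate}
\item Suppose that $\mu$ is not symmetric, or that some $H_i$ is not amenable. By Theorem~\ref{general}, the singularities of $\La$ lie in $\{t<0:\La(t)=\Lp(t)\}$. Can there be infinitely many of them?
\item When $x_c>0$, what replaces the factor $n^{-1/2}$ in~\eqref{sharp} for $0<x\leq x_c$, and when is $I$ twice differentiable at $x_c$?
\item Is $I$ analytic on the whole interval $(\lambda,L)$ for word lengths on mapping class groups?
\end{enumerate}

\end{document}
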